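\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\rr}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\par{\it Proof.-} \ignorespaces}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Steady Planetary Rings of Arbitrary Optical Depth\\
for the Inelastic Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation for inelastic hard
spheres in Keplerian shear, confined by the vertical gravity of the central
body. Using a Gaussian closure, Goldreich and Tremaine predicted in 1978 that
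at each optical depth some coefficient of restitution balances shear heating
against collisional cooling. We prove that such an equilibrium exists for the
Boltzmann equation itself. For every optical depth there is a coefficient
$e\in(1/3,1)$ for which the equation has a nonnegative integrable steady
solution. If the coefficient decreases with the relative speed according to a
prescribed law, under mild conditions, a steady solution again exists at every
optical depth. The solutions have finite moments of all orders. No closure,
vertical averaging, truncation of the kernel or smallness assumption enters
the result. The main estimate bounds the number of collisions per unit time
in terms of the optical depth alone.
\end{abstract}

\section{Introduction}

In this paper, we show that a dilute planetary ring, described by the
nonlinear Boltzmann equation for inelastic hard spheres, has an equilibrium at
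every optical depth. Such a gas has neither walls nor a thermal bath.
Collisions convert orbital shear into random motion, and they also dissipate
that motion. A single collision may raise or lower the energy of the random
motion, and a steady state is possible only if the two effects cancel on
average.

The collisional dynamics of rings was left open by Maxwell in his essay on
Saturn \cite{Max}. The modern theory rests on the work of Goldreich and
Tremaine \cite{GT}. They assumed that the velocity distribution is a triaxial
Gaussian and solved the resulting vertically integrated moment equations. This
gave a relation between the optical depth and the coefficient of restitution
$e$, with $e\approx0.63$ for very thin rings. Since $e$ depends on the impact
speed in real materials, they concluded that a ring adjusts its velocity
dispersion until the relation holds. Later work uses a Krook operator
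\cite{SS}, other moment closures \cite{AT,SJ,LO}, or particle simulations
\cite{WT}. To our knowledge, it has not been proved for any optical depth that
the Boltzmann equation has such an equilibrium.

The closest rigorous results concern spatially homogeneous gases of Maxwell
molecules. Granular shear flow was considered in this setting by Cercignani
\cite{Ce}, and self-similar profiles under small shear were constructed by
James, Nota and Vel\'azquez \cite{JNV} in the elastic case and by Carrillo,
Chan, Duan and Li \cite{CCDL} in the inelastic case. For homogeneous inelastic
hard spheres, steady states with diffusive heating and self-similar cooling
states were obtained in \cite{GPV,MM}, and a priori tail bounds under shear in
\cite{BGP}. The inhomogeneous theory for inelastic hard spheres deals mainly
with data near vacuum \cite{Al} or with nearly elastic gases near a homogeneous
state \cite{Tr,ALT}. For elastic collisions, Arkeryd and Nouri \cite{AN1,AN2}
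constructed large steady solutions in a slab by using the boundary data and the
entropy production. None of these settings covers a ring, which has no
boundary and no known exact state to perturb.

The equation we consider is
\begin{equation}\label{BE}
Tf:=v_3\partial_zf-z\,\partial_{v_3}f+2v_2\partial_{v_1}f
-\tfrac12v_1\partial_{v_2}f=Q(f,f).
\end{equation}
Here $f(z,v)\ge0$ is the density of particles at height $z\in\rr$ with velocity
$v\in\rr^3$ relative to the local circular orbit. We write $u=v-w$ and
$f_*=f(z,w)$, and denote by $\av{\cdot}$ the uniform average over
$\sigma\in S^2$. The collision operator is defined by
\begin{equation}\label{Q}
\int Q(f,f)\,\varphi\,dv=\iint|u|\av{\varphi(v')-\varphi(v)}ff_*\,dv\,dw,
\end{equation}
where
\begin{equation}\label{post}
v'=v-\frac\alpha2(u-|u|\sigma),\qquad w'=w+\frac\alpha2(u-|u|\sigma),\qquad
\alpha=\frac{1+e}2 .
\end{equation}

The main obstacle to solving \eqref{BE} is inelastic collapse. Approximate
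solutions might develop thin cold layers in which the collision frequency is
unbounded. We exclude this by counting collisions at each dyadic scale of
speed. Because the mass is finite, at all but a bounded number of scales a
particle has a fixed chance either to fly freely for a unit time or to have its
next collision at a much larger relative speed. A logarithmic test function
shows that the second event is rare, and the balance of vertical momentum
controls the exceptional scales. A second obstacle is that free motion changes
the speed of a particle by a large factor, which could offset the gain in the
Povzner inequality. Here we use the fact that Keplerian orbits are closed, so
that a free particle always crosses the midplane with the same speed.

Section \ref{model} describes the model and states the theorem. Section
\ref{coll} collects the properties of a single collision, and section
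\ref{reg} solves a regularized problem in which the restitution is adjusted to
the energy of the solution. The uniform estimates are proved in section
\ref{est}, and the regularization is removed in section \ref{lim}.

In summary, we obtain two results. Every optical depth admits a steady state
with a constant coefficient of restitution in $(1/3,1)$. Every optical depth
also admits a steady state for each prescribed speed-dependent law in a broad
class. Uniqueness, stability and the numerical form of the relation in
\cite{GT} are not addressed.

\section{Modelling and main result}\label{model}

\subsection{Dilute rings in the shearing sheet}

In a frame following a circular orbit of unit angular velocity, a free particle
obeys Hill's equations $\ddot X-2\dot Y=3X$, $\ddot Y+2\dot X=0$, $\ddot z=-z$.
In terms of $v=(\dot X,\dot Y+\frac32X,\dot z)$ these are the characteristics
of $T$. Thus \eqref{BE} describes a horizontally uniform patch of identical
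smooth spheres in the dilute limit, without self-gravity; see \cite{GT,LO}. The
total cross section has been absorbed into $f$, so that the mass
\[
\tau=\iint f\,dz\,dv
\]
is four times the normal optical depth.

The flow $\Phi_t$ of $T$ acts linearly on $x=(z,v)\in\rr^4$, preserves Lebesgue
measure, and satisfies $\Phi_\pi=-{\rm Id}$. A function or a set is called
\emph{invariant} if it is preserved by this flow. The basic invariants are
\[
h=(v_1^2+4v_2^2)^{1/2},\qquad I=(z^2+v_3^2)^{1/2},\qquad R=(h^2+I^2)^{1/2}.
\]
We put $v_h=(v_1,v_2)$, and call $f$ \emph{symmetric} if it is even in $v_h$
and even in $(z,v_3)$. Both reflections commute with $T$ and $Q$. Integrals
written without differentials are taken over all the variables involved. We set
\[
\rho(z)=\int f\,dv,\quad \nu(z,v)=\int|u|f_*\,dw,\quad E(f)=\int R^2f,\quad
H(f)=\int f\log f,
\]
and write $Q=Q^+-\nu f$ and $R_*=R(z,w)$.

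\subsection{Restitution laws and steady states}

We allow $e$ in \eqref{post} to be a function of $|u|$. A continuous law
$e:[0,\infty)\to(0,1]$, locally Lipschitz on $(0,\infty)$, is called
\emph{admissible} if for some $\gamma<1$
\begin{equation}\label{adm}
e(0)=1,\qquad e(\infty)<\tfrac13,\qquad 0\le-re'(r)\le\gamma e(r)\ \text{ a.e.},
\qquad \lim_{r\to0}re'(r)=0 .
\end{equation}
Similar monotonicity conditions appear in \cite{AL}. An example is
$e(r)=\min\{1,(r/r_0)^{-0.234}\}$, which has the form measured for ice in
\cite{BHL}. Note that our laws depend on the relative speed, whereas those of
\cite{AL,BHL} depend on its normal component.

A \emph{steady state} is a function $0\le f\in L^1(\rr^4)$ with
$\int|u|ff_*<\infty$ that satisfies \eqref{BE} in the sense of distributions.
Both $Q^+$ and $\nu f$ are then integrable.

\begin{theorem}\label{main}
Let $\tau>0$.
\begin{enumerate}
\item[i)] There is a constant $e\in(1/3,1)$ for which \eqref{BE} has a steady
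state of mass $\tau$.
\item[ii)] For every admissible law $e(\cdot)$, equation \eqref{BE} has a
steady state of mass $\tau$.
\end{enumerate}
In both cases $f$ can be chosen symmetric and such that, for all $p>1$,
\[
\int R^pf<\infty,\qquad \mathop{\rm ess\,sup}_z\int|v|^pf\,dv<\infty,\qquad
\int|u|ff_*\le C(\tau),
\]
where $C(\tau)$ depends only on $\tau$.
\end{theorem}

\begin{remark}\label{scale}
If $f$ is a steady state for the law $e(L\,\cdot)$, then $L^{-4}f(x/L)$ is a
steady state for the law $e(\cdot)$, with the same mass and the same value of
$\int|u|ff_*$. In case i) the velocity dispersion is therefore arbitrary, and
$e$ plays the role of a nonlinear eigenvalue.
\end{remark}

\section{Properties of the collision mechanism}\label{coll}

In this section $\alpha\in[1/2,1]$. We write
$\Delta\varphi=\varphi(z,v')+\varphi(z,w')-\varphi(z,v)-\varphi(z,w)$, so that
the right-hand side of \eqref{Q} equals
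$\frac12\iint|u|\av{\Delta\varphi}ff_*\,dv\,dw$. Recall that
\[
v'+w'=v+w,\qquad |v'|^2+|w'|^2\le|v|^2+|w|^2,\qquad |v'-v|\le|u|.
\]

\begin{lemma}\label{one}
The collision \eqref{post} has the following properties.
\begin{enumerate}
\item[i)] Each coordinate $v_i'$ is uniformly distributed on an interval of
length $\alpha|u|$ containing $v_i$, and likewise for $w_i'$. For $q=h$ and
$q=I$,
\begin{equation}\label{logq}
\av{\log q(z,v')}\ge\log\max\{q(z,v),|u|\}-C
\end{equation}
with an absolute constant $C$.
\item[ii)] $\av{\Delta R^2}=\frac\alpha2\big[(3\alpha-2)|u|^2-3(2-\alpha)u_2^2\big]$.
If $e\le1/3$, this is nonpositive, and it is negative when $u_2\ne0$.
\item[iii)] Let $e>0$ be nonincreasing and locally Lipschitz, and suppose that
$J(r):=e(r)\,(re(r))'>0$ a.e. Then, for $b=\min\{|u|,n\}$ and $\psi\ge0$,
\begin{equation}\label{jac}
\iint b\,J(|u|)\av{\psi(v',w')}dv\,dw\le\iint b\,\psi(v,w)\,dv\,dw .
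\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\sigma_i$ is uniform on $[-1,1]$, and $\sigma=u/|u|$ gives $v'=v$. The
mean of $\log|\xi|$ over an interval is at least the logarithm of the largest
value of $|\xi|$ there, minus $2$. Hence
$\av{\log|v_i'|}\ge\log\max\{|v_i|,|u|\}-C$, which implies \eqref{logq}.

For ii), note that $u'=v'-w'=(1-\alpha)u+\alpha|u|\sigma$ and that
$2\Delta R^2=|u'|^2+3u_2'^2-|u|^2-3u_2^2$, and take the average.

For iii), use the representation $v'=v-\alpha(u\cdot\omega)\omega$,
$\omega\in S^2$, in which $|u|\av{\cdot}$ becomes integration against
$|u\cdot\omega|\,d\omega/2\pi$. For fixed $\omega$ the collision keeps $v+w$ and
the part of $u$ orthogonal to $\omega$, and it multiplies $u\cdot\omega$ by
$-e(|u|)$. This map is injective, and its Jacobian is
$e+e'(u\cdot\omega)^2/|u|\ge e+|u|e'$. Moreover $|u'|\le|u|$, and $b/|u|$ is a
nonincreasing function of $|u|$. A change of variables gives \eqref{jac}.
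\end{proof}

Next we adapt the angle-averaged Povzner inequality (see \cite{BGP}) to a
weight that is constant along orbits.

\begin{lemma}\label{povz}
For every $p\ge4$ there are $\eta\in(0,1)$, $c,C>0$ and an invariant function
$\Psi_p\in C^1(\rr^4)$, all independent of $\alpha$, such that
$2^{-p}R^p\le\Psi_p\le R^p$ and
\begin{equation}\label{pov1}
|u|\av{\Delta\Psi_p}\le-cG+CB,
\end{equation}
where
\[
G=|u|\big(R^p\one_{R_*\le\eta R}+R_*^p\one_{R\le\eta R_*}\big),\qquad
B=|v|^{3/2}R_*^{p-1/2}+|w|^{3/2}R^{p-1/2}.
\]
Moreover, every $\varphi\in C^1(\rr^4)$ that is positively homogeneous of
degree $p$ satisfies
\begin{equation}\label{pov2}
|u|\,|\Delta\varphi|\le C_\varphi(G+B).
\end{equation}
\end{lemma}

\begin{proof}
Since $\Phi_\pi=-{\rm Id}$, an orbit with $I>0$ crosses $z=0$ with two opposite
velocities $\pm v^\circ$. The function $|v^\circ|$ is invariant, smooth on
$\{I>0\}$, and lies between $R/2$ and $R$. Let $0\le\chi\le1$ be smooth, equal
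to $1$ on $[0,\theta]$ and to $0$ on $[2\theta,\infty)$, and set
\[
\Psi_p=\chi(I/R)\,R^p+\big(1-\chi(I/R)\big)|v^\circ|^p .
\]
This function is homogeneous of degree $p$, and
\[
|v|^p\le\Psi_p(0,v)\le|v|^p\big(1+2^p\one_{|v_3|\le4\theta|v|}\big).
\]
Take first $z=0$, $w=0$ and $|v|=1$. Then $|v'|^2$ is uniform on
$[(1-\alpha)^2,1]$ and $|w'|^2$ is uniform on $[0,\alpha^2]$, so that
\[
\av{|v'|^p+|w'|^p}\le\av{|v'|^4+|w'|^4}
=\tfrac13\big[1+(1-\alpha)^2+(1-\alpha)^4+\alpha^4\big]\le\tfrac23 .
\]
By Lemma \ref{one}, each of the events $|v_3'|\le4\theta$ and $|w_3'|\le4\theta$
has probability at most $16\theta$. Fixing $\theta$ by $2^{p+5}\theta=1/6$, we
get $\av{\Delta\Psi_p}\le-1/6$. By uniform continuity and homogeneity, there is
$\eta$ such that $\av{\Delta\Psi_p}\le-cR^p$ whenever $R_*\le\eta R$. Here we
use that $R_*$ controls both $|z|$ and $|w|$. The case $R\le\eta R_*$ is
symmetric, and \eqref{pov2} is immediate in these two regions.

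In the remaining region $R$ and $R_*$ are comparable. For $\varphi$ as in the
statement, and in particular for $\Psi_p$,
\[
|u|\,|\Delta\varphi|\le C|u|^2R^{p-1}\le C|u|^{3/2}\min\{R,R_*\}^{p-1/2}\le CB .
\]
\end{proof}

\section{A regularized problem}\label{reg}

Both parts of Theorem \ref{main} are treated at once by means of a path of
laws $e_\lambda$, $0\le\lambda\le1$. In case i) we take $e_\lambda=1-\lambda$.
In case ii) we take $e_\lambda(r)=e(\lambda r/(1-\lambda))$ and
$e_1=e(\infty)$. Thus $e_0=1$, $e_1<1/3$, and $e_\lambda(r)$ is continuous on
$[0,1]\times(0,\infty)$.

Let $0<\ep\le\min\{1/4,1/3-e_1\}$ and $0<\delta\le1$. Let $M$ be the multiple of
$\exp(-R^2/2)$ of mass $\tau$, so that $E(M)=4\tau$. We consider
\begin{equation}\label{app}
Tf=\kappa\,Q(f,f)+\ep(M-f),\qquad
\kappa(z)=\Big(1+\delta\int(1+R^2)f\,dv\Big)^{-2}.
\end{equation}
Damping factors of this kind go back to \cite{DL}. The restitution law in
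\eqref{app} depends on the solution: it is
\begin{equation}\label{feed}
\ep+(1-\ep)e_{\lambda(f)},\qquad
\lambda(f)=\min\Big\{1,\Big(\frac{E(f)}{4\tau}-1\Big)_+\Big\}.
\end{equation}
The function $J$ of this law satisfies $\ep^2\le J\le1$, and it is not smaller
than the function $J$ of $e_\lambda$. For an admissible law, $J(r)\to1$ as
$r\to0$ and $J\ge(1-\gamma)e^2\ge c(1+r)^{-2\gamma}$. Consequently, in both
cases there is a continuous function $\zeta$, independent of $\ep$, such that
\begin{equation}\label{zeta}
\zeta(0)=0,\qquad \log(1/J(r))\le\zeta(\lambda)(1+r)\quad
\text{for }\lambda\le1/2 .
\end{equation}

\begin{proposition}\label{exapp}
Problem \eqref{app}--\eqref{feed} has a symmetric solution $0\le f\in L^1$ of
mass $\tau$, with finite moments of all orders, such that
\begin{equation}\label{EH}
4\tau\le E(f)\le8\tau,\qquad
H(f)\le H(M)+\frac{\log(1/\ep)}\ep\int\kappa|u|ff_* .
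\end{equation}
If $\lambda(f)<1/2$ and $\bar N=\int\kappa|u|(1+|u|)ff_*$, then for all
$\varphi\in C_c^\infty(\rr^4)$ with $0\le\varphi\le1$,
\begin{equation}\label{smallQ}
\Big|\int\kappa\,Q(f,f)\varphi\Big|^2\le
4\bar N\big(\zeta(\lambda(f))\bar N+4\ep\tau\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: an invariant set.} Let $Q_n$ be obtained by replacing the rate
$|u|$ in \eqref{Q} with $b=\min\{|u|,n\}$. Put $\Lambda=n/\delta$ and
\[
f_1=f+\Lambda^{-1}\kappa\,Q_n(f,f),\qquad
\mathcal Sf=(T+\Lambda+\ep)^{-1}(\Lambda f_1+\ep M).
\]
Since $\kappa\int(1+|v|^2)f\,dv\le1/\delta$, we have $f_1\ge0$. The operator
$(\Lambda+\ep)(T+\Lambda+\ep)^{-1}$ is an average along the flow. It preserves
integrals against invariant functions and does not increase $H$. For
$X=\int\Psi_pf$, inequality \eqref{pov1} gives
\[
(\Lambda+\ep)\int\Psi_p\,\mathcal Sf\le\Lambda X+C_{p,\delta,\tau}X^{1-1/(2p)}
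+\ep\int\Psi_pM .
\]
Hence $\mathcal S$ preserves a bound $X\le A_p$, with $A_p$ large and
independent of $n$.

To estimate the entropy, fix $z$ with $\rho>0$. Let $\mathcal M$ be the Markov
operator on densities of pairs $(v,w)$ that performs a collision with
probability $\varpi=\kappa\rho b/\Lambda\le1$. If $F_0=ff_*/\rho^2$, both
marginals of $\mathcal MF_0$ equal $f_1/\rho$. By \eqref{jac},
$\mathcal M1\le1+\ep^{-2}\varpi$. A collision does not increase $\varpi$, so
Jensen's inequality yields
\[
\iint\mathcal MF_0\log\mathcal MF_0\,dv\,dw\le
\iint\big(F_0\log F_0+\ep^{-2}\varpi F_0\big)dv\,dw .
\]
The left-hand side is at least the sum of the corresponding integrals for the
two marginals. Since $\kappa\iint|u|ff_*\,dv\,dw\le2\rho/\delta$, multiplying by
$\rho/2$ and integrating in $z$ gives
$H(f_1)\le H(f)+\tau/(\ep^2\delta\Lambda)$.

Let $\mathcal K$ be the set of symmetric $f\ge0$ of mass $\tau$ such that
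$\int\Psi_pf\le A_p$ for all integers $p\ge4$, $H(f)\le H(M)+\tau/(\ep^3\delta)$,
and $Tf$ is a measure of total variation at most $2(\Lambda+\ep)\tau$. This set
contains $M$, is convex and weakly compact in $L^1$, and is mapped into itself
by $\mathcal S$.

\emph{Step 2: continuity.} Let $f_k\rightharpoonup f$ in $\mathcal K$. If
$a(v)$ is smooth with compact support in $\{v_3\ne0\}$, testing $Tf_k$ with
$a/v_3$ shows that $\int af_k\,dv$ is bounded in $BV(\rr)$. By
equi-integrability and the moment bounds, it follows that
$\int af_k\,dv\to\int af\,dv$ in $L^1(\rr)$ for every continuous $a$ of
polynomial growth. Along a subsequence and for a.e.\ $z$, the measures
$f_k(z,v)\,dv$ thus converge narrowly, together with their moments. Also
$\lambda(f_k)\to\lambda(f)$. The quantity $\kappa\iint|u|ff_*\,dv\,dw$ is always
at most $2\delta^{-2}$, so the collision terms converge in distributions.
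Therefore $\mathcal Sf_k\rightharpoonup\mathcal Sf$. The weak topology of
$\mathcal K$ is metrizable, and the Schauder--Tychonoff theorem gives a fixed
point $f$. It solves \eqref{app} with $Q_n$ in place of $Q$.

\emph{Step 3: energy and entropy.} We have $f\ge\ep M/(\Lambda+\ep)$. The gain
and loss terms are bounded by $\Lambda f_1$ and $\Lambda f$, which have finite
entropy and moments. Every term of the equation is thus integrable against
$\log f$, and $\int Tf\log f=0$ by integration over the closed orbits. Put
$F=ff_*$, $F'=f(z,v')f(z,w')$ and
\[
D=\int\kappa b\av{\big(\sqrt{JF'}-\sqrt F\big)^2},\qquad
Z=\int\kappa bF\log(1/J).
\]
From $\log y\le2(\sqrt y-1)$ and \eqref{jac} we get
$\int\kappa bF\av{\log(F'/F)}\le Z-D$. The nonnegativity of relative entropy,
used twice, then gives
\[
\ep\big(4\tau-E(f)\big)\le2\ep\big(H(f)-H(M)\big)\le2\ep\int(f-M)\log f\le Z-D .
\]
If $E(f)<4\tau$, collisions are elastic and $Z=0$, which is a contradiction. If
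$E(f)>8\tau$, the restitution is at most $1/3$. Testing with $R^2$ and using
Lemma \ref{one} ii) then gives $E(f)\le4\tau$, again a contradiction. Since
$J\ge\ep^2$, this proves \eqref{EH}. It also shows that $D\le Z+4\ep\tau$. For
$0\le\varphi\le1$, \eqref{jac} and the Cauchy--Schwarz inequality give
\[
\int\kappa\,Q_n(f,f)\varphi\le\int\kappa b\av{|F-JF'|}\le2\sqrt{\bar ND}.
\]
The same holds for $1-\varphi$, and \eqref{smallQ} for $Q_n$ follows from
\eqref{zeta}.

\emph{Step 4: $n\to\infty$.} The moment and entropy bounds of Step 1 do not
depend on $n$, and the equation gives $\|Tf\|_{L^1}\le4\tau/\delta+2\tau$. The
argument of Step 2 applies to a weakly convergent sequence of fixed points and
shows that the limit solves \eqref{app}. The integrals $\int\kappa|u|ff_*$ and
$\bar N$ converge, because their integrands in $z$ converge a.e.\ and are
bounded by $C\rho/\delta$, with $\rho$ convergent in $L^1$. Hence \eqref{EH} and
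\eqref{smallQ} pass to the limit.
\end{proof}

\section{Uniform estimates}\label{est}

In this section $f$ is a solution given by Proposition \ref{exapp}. The
constants $c,C>0$ depend only on $\tau$ and on the exponents $k$, $p$ when these
occur. They do not depend on $\ep$, $\delta$ or the restitution law. Suprema
are essential suprema.

Let $\varphi$ be locally Lipschitz, with $\varphi$ and $T\varphi$ of polynomial
growth. Its \emph{flux} $\int v_3\varphi f\,dv$ belongs to $W^{1,1}(\rr)$, and
\begin{equation}\label{bal}
\frac d{dz}\int v_3\varphi f\,dv=
\int\big[f\,T\varphi+\kappa\,Q(f,f)\varphi+\ep(M-f)\varphi\big]dv .
\end{equation}
In particular the flux is continuous and vanishes at $z=\pm\infty$.

\subsection{Density of fast particles}

The flux gives little weight to particles that move almost horizontally. To
control them we use the bound on integrals of the gain term over planes, an
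idea due to Carleman \cite{Ca} and used for steady problems by Maslova
\cite{Ma}. For $l>0$ define
\[
\mu(l)=\sup_z\int_{|v|>l}f\,dv,\qquad g_l(z,v_3)=\int_{h>l}f\,dv_1dv_2 .
\]

\begin{lemma}\label{graz}
For all $l>0$,
\begin{equation}\label{gl}
\sup g_l\le\frac8l\,\mu(l/3)+C\exp(-l^2/2).
\end{equation}
Let $W>0$ be nondecreasing on $(0,\infty)$, with $W(1)\le1$ and $W(l)/l^k$
nonincreasing for some $k\ge1$. Then
\begin{equation}\label{Wmu}
\sup_{l>0}W(l)\mu(l)\le C\Big(1+\sup_z\int W(|v_3|)f\,dv\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ is even in $v_h$, Jensen's inequality gives
$\nu\ge\rho|v_h|\ge\rho h/2$. If $h(v')>l$, then $\max\{|v|,|w|\}>l/3$. By Lemma
\ref{one}, $v_3'$ has density at most $2/|u|$. Integrating \eqref{app} in $v_h$
over the invariant set $\{h>l\}$, we obtain
\[
(v_3\partial_z-z\partial_{v_3})g_l+\Big(\frac{\kappa\rho l}2+\ep\Big)g_l
\le4\kappa\rho\,\mu(l/3)+C\ep\exp(-l^2/2).
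\]
On almost every circle $I={\rm const}$ this is a differential inequality for an
absolutely continuous periodic function, and the maximum principle gives
\eqref{gl}. The first term on the right can also be replaced by
$2\kappa\rho^2\le2\delta^{-2}$. Thus $g_l$ is bounded uniformly in $l$ for fixed
$\ep$ and $\delta$.

Let $A$ be the supremum on the right of \eqref{Wmu}, which we may assume finite,
and let $\theta\le1/2$. If $|v|>l$ and $|v_3|\le\theta l$, then $h>l/2$. Hence
\[
W(l)\mu(l)\le\theta^{-k}A+2\theta lW(l)\sup g_{l/2}.
\]
In particular $W\mu$ is bounded on every interval $(0,L]$. By \eqref{gl},
\[
W(l)\mu(l)\le\theta^{-k}A+32\,\theta\,6^k\,W(l/6)\mu(l/6)+C .
\]
Choose $32\,\theta\,6^k=1/2$, take the supremum over $(0,L]$, and let
$L\to\infty$.
\end{proof}

\subsection{The number of collisions}

We measure the scale of a collision by
\[
s=\big(|v_h|^2+|w_h|^2+u_3^2\big)^{1/2}.
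\]
Then $|u|\le\sqrt2\,s$, $h\le2s$ and $s\le|v|+|w|$. Moreover $|u|\ge s$ when
$v_h\cdot w_h\le0$. Define the finite quantities
\[
N(r)=\int\kappa\,s\,\one_{s>r}\,ff_*,\qquad N_l=N(l)-N(2l),\qquad
\mathcal N(r)=\int\kappa\,s\min\{1,s^2/r^2\}ff_* .
\]
A \emph{scale} is a number of the form $2^j$, $j\in\mathbb Z$. The first lemma
says that frequent slow collisions require frequent faster ones.

\begin{lemma}\label{doub}
For $0<l\le r$,
\begin{equation}\label{mur}
\mu(l)\le C\,r\,l^{-2}\big(1+\mathcal N(r)\big).
\end{equation}
For every scale $l$,
\begin{equation}\label{doubling}
N(l/2)\le C\big(1+N(l)\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider
\[
\varphi_1=v_3(I^2+r^2)^{-1/2},\qquad\varphi_2=v_3(v_3^2+r^2)^{-1/2}.
\]
Both satisfy $|\varphi_i|\le1$ and $|\partial^2_{v_3}\varphi_i|\le C/r^2$. By
conservation of momentum, $|\Delta\varphi_i|\le C\min\{1,|u|^2/r^2\}$. The last
two terms in \eqref{bal} therefore have norm at most $C(1+\mathcal N(r))$ in
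$L^1(dz)$. Since $|T\varphi_1|\le1$, the flux of $\varphi_1$ is bounded by
$C(1+\mathcal N(r))$.

The two fluxes agree at $z=0$, because
$v_3\varphi_1\le v_3\varphi_2\le(1+|z|/r)v_3\varphi_1$. In addition,
$z\,T\varphi_2\le0$. Integrating \eqref{bal} for $\varphi_2$ from $0$ to $z$
gives
\[
\sup_z\int\frac{v_3^2}{(v_3^2+r^2)^{1/2}}\,f\,dv\le C\big(1+\mathcal N(r)\big).
\]
Now \eqref{mur} follows from \eqref{Wmu} with $W(l)=l^2(l^2+r^2)^{-1/2}$ and
$k=2$.

In particular, $N_l\le4\tau l\mu(l/2)\le C(r/l)(1+\mathcal N(r))$ for $l\le r$.
Take $r=Al$ with $A\ge1$. Summing over the scales $l'<l$,
\[
\mathcal N(r)\le N(l)+\sum_{l'<l}\Big(\frac{2l'}r\Big)^2N_{l'}
\le N(l)+\frac CA\big(1+\mathcal N(r)\big).
\]
For a large fixed $A$ this yields $1+\mathcal N(Al)\le2(1+N(l))$. Hence
$N_{l/2}\le C(1+N(l))$, which proves \eqref{doubling}.
\end{proof}

The second lemma shows that a particle rarely collides at a relative speed much
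larger than its own horizontal or vertical amplitude.

\begin{lemma}\label{logl}
For $q=h$ and $q=I$, and for all $r>0$,
\[
\int\kappa|u|\log_+\frac{|u|}{\max\{q,r\}}\,ff_*\le
C+C\int\kappa|u|\,\one_{\max\{q,|u|\}>r}\,ff_* ,
\]
where $q$ is evaluated at $(z,v)$.
\end{lemma}

\begin{proof}
The function $\varphi=\log\max\{q,r\}$ is invariant. We have
\[
\av{\varphi(z,v')}-\varphi(z,v)\ge\log_+\frac{|u|}{\max\{q,r\}}
-C\,\one_{\max\{q,|u|\}>r}.
\]
Indeed, this is trivial if $\max\{q,|u|\}\le r$, and it follows from
\eqref{logq} otherwise. By \eqref{bal},
$\int\kappa\,Q(f,f)\varphi=\ep\int\varphi\,(f-M)$. The functions $f$ and $M$
have the same mass, and $\varphi(x)-\varphi(y)\le\log_+q(x)+\log_+(1/q(y))$.
Therefore
\[
\int\varphi\,(f-M)\le\int f\log_+q+\int M\log_+(1/q)\le C .
\]
\end{proof}

We can now prove the main estimate.

\begin{theorem}\label{count}
$N(0)\le C$. In particular, $\int\kappa|u|ff_*\le C$.
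\end{theorem}

\begin{proof}
Let $K\ge2$ be a number to be chosen. Until it is chosen, the constants do not
depend on $K$. For a scale $l$ put
\[
j_l(z)=\int_{|w|\le20Kl}|w|f(z,w)\,dw .
\]
Call $l$ \emph{good} if $\int j_l\,dz\le\tau l$, and \emph{bad} otherwise.
Summing a geometric series gives $\sum_l l^{-1}\int j_l\,dz\le40K\tau$. There are
thus at most $40K$ bad scales.

\emph{Step 1: splitting the collision frequency.} Fix a scale $r$ and set
\[
\beta_1=\kappa\int|u|\,\one_{|u|\le K\max\{h,r\}}f_*\,dw,\qquad
\beta_2=1+\ep+\kappa\nu-\beta_1 .
\]
Lemma \ref{logl} with $q=h$ and \eqref{doubling} imply
\begin{equation}\label{b2}
\int\beta_2f\le2\tau+\frac{C(1+N(r/2))}{\log K}\le C+\frac{C}{\log K}\,N(r).
\end{equation}
The loss rate in \eqref{app} is $\kappa\nu+\ep\le\beta_1+\beta_2$, and the source
is at least $\kappa Q^+$. Duhamel's formula gives
\[
\int\beta_2f\ge\int\kappa Q^+(x)\int_0^1\beta_2(\Phi_tx)
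\exp\Big(-\int_0^t(\beta_1+\beta_2)(\Phi_{t'}x)\,dt'\Big)dt\,dx .
\]
Put $\Theta(x)=\int_0^1\beta_1(\Phi_tx)\,dt$. Since $\beta_2\ge1$, the integral
in $t$ is at least $\frac12\exp(-\Theta(x))$. Consequently
\begin{equation}\label{duh}
2\int\beta_2f\ge\int\kappa|u|\av{\exp(-\Theta(z,v'))}ff_* .
\end{equation}

\emph{Step 2: survival at good scales.} Let $l\ge r$ be good. Consider a pair
with $l<s\le2l$ and $v_h\cdot w_h\le0$, so that $|u|>l$. We claim that
\begin{equation}\label{surv}
\av{\exp(-\Theta(z,v'))}\ge c .
\end{equation}
Let $(y(t),V(t))=\Phi_t(z,v')$. Along this orbit
$h\le2(|v_h|+|u|)\le10l$. For any velocity $\tilde w$,
\[
|V-\tilde w|\,\one_{|V-\tilde w|\le10Kl}\le
3|V|+|\tilde w|\,\one_{|\tilde w|\le20Kl},
\]
as one sees by separating the cases $|\tilde w|\le2|V|$ and $|\tilde w|>2|V|$.
Hence
\[
\beta_1(y,V)\le3\rho(y)|V_3|+30\,l\rho(y)+j_l(y).
\]
On $[0,1]$ the function $y(t)$ has at most two intervals of monotonicity, and
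$\dot y^2=V_3^2=\xi^2+z^2-y^2$ with $\xi=v_3'$. It follows that
\[
\Theta(z,v')\le6\tau+2\int_{y^2<\xi^2+z^2}
\frac{30\,l\rho(y)+j_l(y)}{(\xi^2+z^2-y^2)^{1/2}}\,dy .
\]
The variable $\xi$ has density at most $2/l$, so the event
$\Omega=\{|\xi|\ge l/16\}$ has probability at least $3/4$. For every real $a$,
\[
\av{\one_\Omega\one_{\xi^2>a}\,(\xi^2-a)^{-1/2}}\le
4l^{-1/2}\av{\big||\xi|-\sqrt{a_+}\big|^{-1/2}}\le C/l .
\]
Since $l$ is good, we conclude that $\av{\one_\Omega\Theta(z,v')}\le C$. Jensen's
inequality on $\Omega$ proves \eqref{surv}, with $c$ independent of $K$.

\emph{Step 3: summation.} The reflection $w_h\mapsto-w_h$ preserves $s$ and
$f_*$. Pairs with $v_h\cdot w_h\le0$ therefore carry at least half of $N_l$.
Combining \eqref{b2}, \eqref{duh} and \eqref{surv},
\[
\sum_{l\ge r,\ l\text{ good}}N_l\le C+\frac C{\log K}\,N(r).
\]
We now fix $K$, depending only on $\tau$, so that the last coefficient is at
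most $1/2$. As $N(r)=\sum_{l\ge r}N_l$, for every scale $r$ we obtain
\begin{equation}\label{bad}
N(r)\le C+2\sum_{l\ge r,\ l\text{ bad}}N_l .
\end{equation}
Let $l_1>\dots>l_m$ be the bad scales, and put $S_i=N_{l_1}+\dots+N_{l_i}$,
$S_0=0$. By \eqref{doubling} and \eqref{bad},
\[
N_{l_i}\le N(l_i)\le C\big(1+N(2l_i)\big)\le C(1+S_{i-1}).
\]
Thus $1+S_m\le(1+C)^{40K}$. Letting $r\to0$ in \eqref{bad} ends the proof.
\end{proof}

\begin{corollary}\label{press}
The pressure $P(z)=\int v_3^2f\,dv$ and the function $\mu$ satisfy
\[
\sup P\le C,\qquad\mu(l)\le C\min\{l^{-1},l^{-2}\},\qquad
\sup_z\int|v|^{3/2}f\,dv\le C .
\]
For each $\ep$ one can choose $\delta$ so small that
\begin{equation}\label{kap}
\int(1-\kappa)\rho\,dz\le\ep\tau .
\end{equation}
\end{corollary}

\begin{proof}
Taking $\varphi=v_3$ in \eqref{bal} gives
\begin{equation}\label{hydro}
P'=-z\rho-\ep\int v_3f\,dv ,
\end{equation}
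so $P\le C$ by \eqref{EH}. The two bounds on $\mu$ follow from \eqref{mur} with
$r=l$ and from \eqref{Wmu} with $W=l^2$. Integrating $l^{1/2}\mu(l)$ gives the
third bound.

By \eqref{EH} and Theorem \ref{count}, the entropy and the energy are bounded
independently of $\delta$. For fixed $\ep$, the densities $\rho$ are therefore
equi-integrable. The set $\{1-\kappa>\ep/2\}$ has measure at most $C\delta/\ep$,
and \eqref{kap} follows.
\end{proof}

From now on $\delta$ is chosen in this way.

\subsection{Tails and thickness of the ring}

\begin{proposition}\label{tails}
For every $p\ge4$ we have $\int R^{p-1/2}f\le C$ and $\mu(l)\le Cl^{-p-1}$.
Consequently $\sup_z\int|v|^pf\,dv\le C$ for every $p>1$, and, uniformly in
$\ep$,
\begin{equation}\label{flat}
\lim_{\theta\to0}\ \sup_z\int_{|v_3|\le\theta}|v|^2f\,dv=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=1+\int R^{p-1/2}f$, which is finite. By Corollary \ref{press},
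$\int Bff_*\le CY$. Testing \eqref{app} with $\Psi_p$ and using \eqref{pov1},
\begin{equation}\label{GY}
\int\kappa Gff_*+\ep\int R^pf\le CY .
\end{equation}
Let $\Pi(z)=\int v_3^2R^{p-1}f\,dv$, the flux of $v_3R^{p-1}$. By \eqref{bal},
\eqref{pov2} and \eqref{GY},
\begin{equation}\label{Pi}
\Pi'=-z\int R^{p-1}f\,dv+\mathcal R,\qquad\|\mathcal R\|_{L^1}\le CY .
\end{equation}
The function $\rho_0(z)=\kappa\int_{R_*\le6}f_*\,dw$ is supported in $[-6,6]$.
By \eqref{EH} and \eqref{kap}, its integral is at least $\tau/2$. If $R_*\le6$
and $R\ge L_0:=\max\{30,6/\eta\}$, then $|v|\le2|u|$, and so
$v_3^2R^{p-1}\le2G$. Hence
\[
\int\rho_0\Pi\,dz\le2\int\kappa Gff_*+\tau L_0^{p-1}\sup P\le CY ,
\]
and $\Pi(z_0)\le CY$ for some $z_0\in[-6,6]$. Integrate \eqref{Pi} on both sides
of $z_0$, and note that $z\,{\rm sgn}(z-z_0)\ge|z|-12$. This gives
\[
\int|z|R^{p-1}f\le2\Pi(z_0)+\|\mathcal R\|_{L^1}+12\int R^{p-1}f\le CY .
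\]
Returning to \eqref{Pi}, we find $\sup\Pi\le CY$. By \eqref{Wmu},
$\mu(l)\le CYl^{-p-1}$. Therefore
\[
\int_{R>3l}f\le\int_{|z|>l}f+2l\mu(l)\le CYl^{-p},
\]
and
\[
Y\le1+C\int_0^\infty l^{p-3/2}\min\{1,Yl^{-p}\}\,dl\le CY^{1-1/(2p)} .
\]
Thus $Y\le C$. The bounds on $\int|v|^pf\,dv$ follow from the decay of $\mu$ and
from $\mu(l)\le C/l$. Finally, for $2\theta\le l\le L$, splitting the integral at
$|v|=l$ and $|v|=L$ gives
\[
\int_{|v_3|\le\theta}|v|^2f\,dv\le Cl+C/L+2\theta L^2\sup g_{l/2}.
\]
Together with \eqref{gl}, this proves \eqref{flat}.
\end{proof}

It remains to show that no part of the ring settles into the midplane.

\begin{lemma}\label{thick}
There is $\theta>0$ such that, for all small $\ep$ and all $0<r<\theta$,
\[
\int_{I\le r}f\le\ep\tau+\frac C{\log(\theta/r)} .
\]
\end{lemma}

\begin{proof}
Since $E(f)\ge4\tau$ and $\int R^4f\le C$, the set $\{R>1\}$ has mass at least
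$c$. For $a\le1/2$, its part in $\{|z|\le a\}$ has mass at most
$2a\mu(1/4)\le Ca$. Hence $\int|z|\rho\,dz\ge c$. By \eqref{hydro} and symmetry,
\[
P(z)\ge\frac12\int|y|\rho(y)\,dy-\tau|z|-C\ep\ge c
\]
when $|z|$ and $\ep$ are small. By \eqref{flat} and the bound on
$\int|v|^4f\,dv$, there is $\theta>0$ such that
$\int_{|w_3|>2\theta}f_*\,dw\ge c$ for a.e.\ $|z|\le\theta$. If $I(z,v)\le r$ and
$|w_3|>2\theta$, then $|u|\ge\theta$. Lemma \ref{logl} with $q=I$ and Theorem
\ref{count} give $c\,\theta\log(\theta/r)\int_{I\le r}\kappa f\le C$. We conclude
by \eqref{kap}.
\end{proof}

\section{Existence of steady states}\label{lim}

Denote by $f_\ep$ the solutions studied above. Along a sequence $\ep\to0$ they
converge narrowly, with all their moments, to a symmetric measure $f$ of mass
$\tau$. We may assume that $\lambda(f_\ep)\to\lambda\in[0,1]$.

\subsection{Passage to the limit}

By Lemma \ref{thick}, $f(\{I=0\})=0$. By Theorem \ref{count}, $Tf$ is a finite
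measure, and so
\[
f=\int_0^\infty\exp(-t)\,(\Phi_t)_\#(f+Tf)\,dt .
\]
We deduce the following property:
\begin{equation}\label{orb}
f(A)=0\quad\text{if every orbit with $I>0$ spends zero time in the Borel set $A$.}
\end{equation}
In particular $f(\{v_3=0\})=0$, and the $z$-marginal of $f$ has a density
$\rho\in L^1$. We write $f=f_z(dv)\,dz$ and $ff_*=f_z(dv)f_z(dw)\,dz$. By lower
semicontinuity, $f$ inherits the bounds of Proposition \ref{tails}, as well as
$\mu(l)\le C/l$.

\begin{proposition}\label{limit}
The measure $f$ satisfies $\int|u|ff_*\le C(\tau)$ and solves \eqref{BE} in
distributions, with the law $e_\lambda$.
\end{proposition}

\begin{proof}
Let $k_\ep(z,v,w)$ be continuous functions with $|k_\ep|\le C|u|^2$ that
converge locally uniformly to $k$. We claim that
\begin{equation}\label{prod}
\int\kappa_\ep k_\ep f_\ep f_{\ep*}\longrightarrow\int k\,ff_* .
\end{equation}
By \eqref{kap} and Proposition \ref{tails}, the factor $\kappa_\ep$ may be
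dropped. By the same proposition, the region where $|z|+|v|+|w|$ is large
contributes uniformly little. So does the region where $|v_3|$ and $|w_3|$ are
both small. Using a partition of unity, and exchanging $v$ and $w$ if necessary,
we may assume that the functions $k_\ep$ are supported in a fixed compact subset
of $\{|v_3|>\theta\}$. On $\{|v_3|>\theta\}$ the product measures have mass at
most $C/\theta$. By uniform approximation it then suffices to treat
$k_\ep=k=a(v)\psi(z,w)$, with $a,\psi$ smooth and compactly supported, and $a$
supported in $\{|v_3|>\theta\}$.

The functions $A_\ep=\int af_\ep\,dv$ are uniformly bounded. Apply \eqref{bal}
with $\varphi=a/v_3$. Since $|u|\,|\Delta\varphi|\le C|u|^2$, we get
\[
|A_\ep'|\le C\big(1+(1+|z|)\rho_\ep\big).
\]
The narrow limit of $\rho_\ep$ has no atoms, so the functions $A_\ep$ are
asymptotically equicontinuous on compact sets. They converge locally uniformly
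to $\int a\,f_z(dv)$. As $\int\psi f_\ep\,dw$ converges narrowly in $z$, this
proves \eqref{prod}.

The choice $k=\min\{|u|,n|u|^2\}$ with $n\to\infty$ gives the bound on
$\int|u|ff_*$. The choice $k_\ep=\frac12|u|\av{\Delta\varphi}$, with
$\varphi\in C_c^\infty(\rr^4)$ and the law \eqref{feed}, gives the equation.
\end{proof}

\subsection{Absolute continuity}

\begin{proposition}\label{ac}
The measure $f$ has a density in $L^1(\rr^4)$.
\end{proposition}

\begin{proof}
The measures $Q^+$ and $\nu f$ are finite. The mass flux $\int v_3f_z(dv)$ is
constant and integrable, hence zero. If $\nu(z,v)=0$ and $\rho(z)>0$, then $f_z$
is concentrated at $v$, and so $v_3=0$. Thus $\nu>0$ holds $f$-a.e.

Let $\beta$ be the average over the flow of a nonnegative function in
$C_c^\infty(\rr^4)$. Testing the equation with $\beta$ gives
$\int\beta\nu\,df=\int\beta\,dQ^+$. The balance law for the flux of
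$\beta v_3(1+I^2)^{-1/2}$ then gives, for a.e.\ $z$,
\[
\int\beta\,\frac{v_3^2}{(1+I^2)^{1/2}}\,f_z(dv)\le\int\beta\,d(f+2Q^+).
\]
By using a countable dense family of test functions, we extend both relations
to all invariant Borel functions $\beta\ge0$, for $z$ outside a single null set.
For these $z$ and for every invariant Borel set $S$,
\begin{equation}\label{null}
Q^+(S)=0\quad\Longrightarrow\quad f(S)=0\ \text{ and }\
f_z(S_z\setminus\{v_3=0\})=0,
\end{equation}
where $S_z$ is the section of $S$ at height $z$.

Let $A\subset\rr^4$ be a Borel set of Lebesgue measure zero. Fix $z$ such that
\eqref{null} holds, $A_z$ is null and $f_z(\{v_3=0\})=0$. Fix $w$ as well. Let
$\mathcal V$ be any compact set of velocities $v\ne w$ with $v_3\ne0$ and
$\av{\one_{A_z}(v')}>0$. We show that $f_z(\mathcal V)=0$.

Let $v(t)\ne w$ be a regular $C^1$ curve. Then $v'=O(t)+\varrho(t)\sigma$, with
$O=w+(1-\alpha/2)u$ and $\varrho=\alpha|u|/2$. Since $\alpha$ is nonincreasing
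in $|u|$, we have $\dot O\cdot\dot v\ge|\dot v|^2/2$ a.e. The locally Lipschitz
map $(t,\sigma)\mapsto v'$ has Jacobian
$\varrho^2|\dot O\cdot\sigma+\dot\varrho|$, which is therefore nonzero a.e. By
the area formula the preimage of $A_z$ is null. It follows that $\mathcal V$
meets every regular curve in a set of zero length.

Let $S$ be the union of the orbits through $\{z\}\times\mathcal V$. The flow maps
the section at height $z$ to the section at height $y$ by local
diffeomorphisms, as long as $v_3\ne0$ at both ends. Hence
$S_y\setminus\{v_3=0\}$ also meets every regular curve in a set of zero length.
By Fubini's theorem, $S_y$ has zero area on every sphere. This holds for every
$y$, so $Q^+(S)=0$ by the definition of the gain term. Now \eqref{null} gives
$f_z(\mathcal V)=0$.

By inner regularity, $|u|\av{\one_{A_z}(v')}=0$ for $f_z$-a.e.\ $v$. Integrating
in $w$ and $z$ yields $Q^+(A)=0$, so $Q^+$ is absolutely continuous. Finally,
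the union $S'$ of the orbits that spend positive time in $A$ is invariant and
Lebesgue null. We have $f(S')=0$ by \eqref{null}, and $f(A\setminus S')=0$ by
\eqref{orb}.
\end{proof}

\subsection{The coefficient of restitution}

We can now finish the proof of Theorem \ref{main}. By Propositions \ref{limit}
and \ref{ac}, $f$ is a steady state of mass $\tau$ for the law $e_\lambda$, and
it satisfies the stated bounds. It remains to locate $\lambda$.

Suppose that $e_\lambda\le1/3$ everywhere. Testing \eqref{BE} with $R^2$ gives
$\int|u|\av{\Delta R^2}ff_*=0$. This contradicts Lemma \ref{one} ii), because
$f$ is a nonzero integrable function. Hence $\lambda<1$, and in case i) we have
$1-\lambda>1/3$.

Suppose next that $\lambda=0$, so that collisions are elastic. The quantity
$\bar N$ is bounded uniformly in $\ep$ by Theorem \ref{count} and Proposition
\ref{tails}. Passing to the limit in \eqref{smallQ} gives $Q(f,f)=0$, and
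therefore $Tf=0$. We use Abrahamsson's theorem \cite{Ab}: for nonnegative
initial data in $L^1((1+|v|^2)dv)$, the energy-conserving solution of the
spatially homogeneous elastic hard-sphere Boltzmann equation converges in $L^1$
to a Maxwellian. For a.e.\ $z$, the function $f(z,\cdot)$ is a stationary
solution of that equation, so it is a Maxwellian or zero. Since it is even in
$v_h$,
\[
\int v_1^2f=\int v_2^2f>0 .
\]
On the other hand, testing $Tf=0$ with $v_1v_2$ gives
$\int v_1^2f=4\int v_2^2f$. This contradiction shows that $\lambda>0$.

In case i) we have proved that $e=1-\lambda\in(1/3,1)$. In case ii), $f$ is a
steady state for the law $e(L\,\cdot)$ with
$L=\lambda/(1-\lambda)\in(0,\infty)$. The dilation in Remark \ref{scale} turns it
into a steady state for the prescribed law, with the same mass. Theorem
\ref{main} is proved.\hfill$\Box$

\end{document}
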